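# Three points can have a noncompact closed convex hull in a Hadamard space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-dimensional Hadamard space containing three points whose closed convex hull is not compact. This answers a 1993 question of Gromov in the negative. We then prove that every bounded separable Hadamard space embeds isometrically in the closed convex hull of three points of some Hadamard space. In particular, the "convex hull finite property", a common hypothesis in the theory of equilibrium problems, can fail. Finally, we show that resolvents of bifunctions exist without this hypothesis, answering a question of Khatibzadeh and Mohebbi.

## 1. Introduction

A *Hadamard space* is a complete CAT(0) space. We write $\operatorname{conv}F$ for the smallest convex set containing $F$, and $\overline{\operatorname{conv}}\,F$ for its closure.

In linear spaces, the existence theory of equilibrium problems rests on the compactness of convex hulls of finite sets. In Hadamard spaces this tool has been unavailable. Després and Pischke [DP] obtain equilibria from a KKM lemma on such hulls, combined with pseudomonotonicity and weak compactness. For their resolvent method, they must assume that the subproblems are solvable.

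Other authors [SV, KK] assume the *convex hull finite property* (CHFP): for every nonempty finite set $F$, every continuous self-map of $\overline{\operatorname{conv}}\,F$ has a fixed point. Behind this hypothesis lies a basic problem about nonpositive curvature.

> **Question** (Gromov [Gr, 6.B₁(f)]; see also [Ba2]). Is the closed convex hull of a compact subset of a Hadamard space always compact? Is this true for finite subsets?

### Previous results

The answer is positive in Hilbert spaces, in $\mathbb R$-trees and in locally compact Hadamard spaces. To my knowledge the general question has remained open, even for three points. The closest results I know are the following.

* Basso, Krifon and Soultanis [BKS] gave a counterexample in the larger class of complete metric spaces with a conical geodesic bicombing. They left the CAT(0) case open.
* Lytchak and Petrunin [LP] showed that three-point convex hulls in generic Riemannian manifolds of dimension at least three are typically not closed.
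* Monod [Mo2] constructed a bounded Hadamard space without extreme points.

The literature is cited from memory, as I could not carry out a search.

### New results

**Theorem A.** There is a Hadamard space $X$ containing three points whose closed convex hull is not compact. The space $X$ is the Euclidean cone over a locally finite metric graph. In particular, it is two-dimensional and is locally compact away from one point. There is also such an example that is CAT($-1$), with a hyperbolic cone in place of the Euclidean one.

The example is minimal in three respects. Two points span a segment, finite subsets of $\mathbb R$-trees span finite trees, and local compactness at every point would force the hull to be compact.

The next theorem shows that three-point hulls are in fact universal.

**Theorem B.** There is an absolute constant $c>0$ with the following property. Every separable Hadamard space $Y$, with a base point $y_0$, embeds isometrically in a separable Hadamard space $Z$ such that for every $R>0$ there are $z_1,z_2,z_3\in Z$ with
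$$\overline B_Z(y_0,cR)\subseteq\overline{\operatorname{conv}}\{z_1,z_2,z_3\}\subseteq \overline B_Z(y_0,R).$$
Consequently, a Hadamard space embeds isometrically in the closed convex hull of three points of some Hadamard space **if and only if it is bounded and separable**.

Section 6 returns to equilibrium problems. Corollary C shows that the CHFP and Ky Fan's existence theorem both fail on three-point hulls. Theorem D shows that resolvents of convex undermonotone bifunctions nevertheless exist in every Hadamard space. This settles the question from [KM] recorded in [DP, Remark 5.7].

### The idea

In a Euclidean cone, two points at radius $r$ and angular distance $2\eta<\pi$ have their midpoint at radius $r\cos\eta$. Suppose that
$$\sum\eta_n=\infty,\qquad \sum\eta_n^2<\infty .$$
Then successive midpoints can travel an infinite angular distance while staying away from the apex.

A cone over a graph is CAT(0) when the graph has no cycle shorter than $2\pi$. With $\eta_n\asymp1/n$, cycles in the $n$-th generation of midpoints must therefore have at least a constant times $n$ edges. If that generation has $2^n$ vertices, this is only a logarithmic girth requirement, and it can be met greedily.

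The greedy step is in the spirit of Erdős and Sachs [ES]. Attaching arcs between distant points resembles Tits's free construction of generalized polygons. As I recall, angles that are square-summable but not summable also underlie Monod's example.

## 2. Standard facts

Metric graphs are connected and locally finite, and they carry their path metric. The *girth* is the infimum of the lengths of embedded cycles.

The Euclidean cone $C(\Gamma)$ consists of the points $tv$, with $t\ge0$ and $v\in\Gamma$. All points $0v$ are identified to an apex $o$, and
$$d(sv,tw)^2=s^2+t^2-2st\cos\min\{d_\Gamma(v,w),\pi\}.$$
We write $|tv|=t$. For $t>0$, we call $v$ the *direction* of $tv$.

We use the following published results.

**(F1) Cones** [BH, I.5.9, II.1.15, II.3.14]. A complete metric graph of girth at least $2\pi$ is CAT(1). By Berestovskii's theorem, its Euclidean cone is a Hadamard space and its hyperbolic cone is a complete CAT($-1$) space.

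**(F2) Reshetnyak gluing** [BH, II.11.1]. Gluing two CAT(0) spaces by an isometry between complete convex subsets gives a CAT(0) space. Both pieces embed isometrically in it.

**(F3) The Berg–Nikolaev theorem** [BN]. A geodesic space is CAT(0) if and only if every four points satisfy
$$d(z_1,z_3)^2+d(z_2,z_4)^2\le\sum_{k\in\mathbb Z/4}d(z_k,z_{k+1})^2. \tag{Q}$$
In a CAT(0) space one also has
$$\langle\overrightarrow{xy},\overrightarrow{uv}\rangle:=\tfrac12\big(d(x,v)^2+d(y,u)^2-d(x,u)^2-d(y,v)^2\big)\le d(x,y)\,d(u,v). \tag{CS}$$

The next two facts are needed only in Section 6.

**(F4) Convex sets** [Ba1, Mo1]. In a Hadamard space, the nearest-point projection onto a nonempty closed convex set is 1-Lipschitz. A family of bounded closed convex sets with the finite intersection property has nonempty intersection.

**(F5) Barycenters** [St]. Given points $y_1,\dots,y_m$ of a Hadamard space and probability weights $t_i$, the function $\sum t_i d(\cdot,y_i)^2$ has a unique minimizer $b$. It depends continuously on the weights. For every point $p$ and every lower semicontinuous convex function $h$,
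$$\sum t_i d(p,y_i)^2\ge d(p,b)^2+\sum t_i d(b,y_i)^2,\qquad h(b)\le\sum t_i h(y_i).$$

## 3. The graph

To *attach an ear of length $L$* to a graph is to join two distinct points $u,w$ by a new arc of length $L$. Every new cycle has length at least $L+d(u,w)$, where the distance is measured before the attachment.

Set
$$N=2^{32},\qquad \sigma=\frac{5\pi}{8N},\qquad \ell=\pi-\frac\sigma2,\qquad \eta_n=\frac{8\pi}{n}\quad(n\ge32).$$
Thus $\ell<\pi$, $\;2\ell+\sigma=2\pi$, and $\eta_n\le\pi/4$.

### 3.1. The seed

Let $O$ be a circle of length $5\pi/2$.

**Lemma 1.** By attaching two successive finite families of ears of length $\ell$ to $O$, one can obtain a graph $G_{32}$ of girth at least $2\pi$ that contains a set $V_{32}$ of $N$ points at pairwise distance at least $2\pi$.

*Proof.* Mark $4N$ equally spaced points on $O$. Their spacing is $\sigma$. Join each of the $2N$ antipodal pairs by an ear of length $\ell$, and call the resulting graph $G'$. These ears are pairwise disjoint.

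There are three kinds of cycles in $G'$.

* A cycle using no ear has length $5\pi/2$.
* A cycle using exactly one ear has length $\ell+5\pi/4>2\pi$.
* A cycle using at least two ears also uses at least two edges of $O$. Its length is at least $2\ell+2\sigma>2\pi$.

Let $M$ be the set of the $2N$ ear midpoints. A path between distinct points of $M$ traverses two half-ears and at least one edge of $O$. Hence distinct points of $M$ are at distance at least $\ell+\sigma$ in $G'$.

Partition $M$ into $N$ pairs and join each pair by an ear of length $\ell$. This gives $G_{32}$. Let $V_{32}$ be the set of midpoints of these new ears, which are again pairwise disjoint.

A cycle using a new ear also contains a path in $G'$ between distinct points of $M$. Its length is therefore at least $\ell+(\ell+\sigma)=2\pi$. Likewise, a path between distinct points of $V_{32}$ has length at least
$$\ell/2+(\ell+\sigma)+\ell/2=2\pi.\qquad∎$$

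We call $G_{32}$ the *seed*.

### 3.2. Infinitely many generations

**Lemma 2.** There are finite graphs $G_{32}\subset G_{33}\subset\cdots$ of girth at least $2\pi$, and sets $V_n\subset G_n$ with $|V_n|=2^n$, such that for every $n\ge32$:

1. $G_{n+1}$ is obtained from $G_n$ by attaching $2^{n+1}$ ears of length $2\eta_n$ with ends in $V_n$;
2. each point of $V_n$ is an end of at most eight of these ears;
3. $V_{n+1}$ is the set of midpoints of these ears.

*Proof.* Suppose that $G_n$ and $V_n$ have been constructed. We attach the next ears one at a time, preserving the girth bound and condition 2. Regard each ear as two edges of length $\eta_n$.

Suppose that fewer than $2^{n+1}$ ears have been attached so far. Call a point of $V_n$ *available* if it is an end of fewer than eight of them. These ears have fewer than $2^{n+2}$ ends in total, so fewer than $2^{n-1}$ points of $V_n$ are unavailable. Thus more than $2^{n-1}$ are available.

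Fix an available point $u$. We count the points of $V_n$ at distance less than $2\pi$ from $u$ in the current graph.

The seed meets the remaining edges only in $V_{32}$. If a shortest path between points of $V_n$ uses a seed edge, it therefore contains a path inside the seed between distinct points of $V_{32}$. By Lemma 1, its length is then at least $2\pi$.

So the shortest paths we are counting use only non-seed edges. Each such edge has length at least $\eta_n$, so each path has fewer than $2\pi/\eta_n=n/4$ edges. Every vertex meets at most $2+8=10$ non-seed edges. The number of points in question, including $u$, is therefore at most
$$\sum_{j=0}^{\lfloor n/4\rfloor}10^j\le 2\cdot10^{n/4}<2^{n-1}.$$
The last inequality holds because $(16/10)^{n/4}\ge1.6^8>4$.

Hence some available point $w$ is at distance at least $2\pi$ from $u$. Attach the next ear between $u$ and $w$. This preserves both the girth bound and condition 2. ∎

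Let $\Gamma=\bigcup_nG_n$, with its path metric.

**Lemma 3.** The graph $\Gamma$ is locally finite, complete and unbounded, and its girth is at least $2\pi$.

*Proof.* Degrees are at most ten, and every cycle lies in some $G_n$.

A path from the seed to a point outside $G_n$ must traverse an edge from $V_j$ to $V_{j+1}$ for each $32\le j<n$. Its length is at least $\sum_{j=32}^{n-1}\eta_j$, which tends to infinity with $n$. Thus $\Gamma$ is unbounded, and every bounded subset lies in one of the compact sets $G_n$. Completeness follows. ∎

## 4. Proof of Theorem A

Let $X=C(\Gamma)$. By (F1) and Lemma 3, it is a Hadamard space. It is separable, and $X\setminus\{o\}$ is homeomorphic to the locally compact space $\Gamma\times(0,\infty)$.

Every embedded arc $\alpha\subset\Gamma$ of length at most $\pi$ is a shortest path. Otherwise its union with a shorter path would contain a cycle of length less than $2\pi$. The cone over $\alpha$ is therefore isometric to a convex planar sector whose angle is the length of $\alpha$. We call these subsets of $X$ *sectors*.

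Call $A\subseteq X$ *sector-convex* if its intersection with every sector is convex. Convex sets are sector-convex. We will need the weaker notion in Section 5.

Let $a_1,a_2,a_3$ be equally spaced points of $O$. They divide $O$ into arcs of length $5\pi/6$. Define
$$c=\cos\frac{5\pi}{12}\cdot\cos^2\frac\ell2\cdot\prod_{n=32}^\infty\cos\eta_n .$$
Every factor is positive, and $\sum(1-\cos\eta_n)\le\frac12\sum\eta_n^2<\infty$. Hence $c>0$.

**Proposition 4.** Let $R>0$. Every sector-convex set $A$ containing $Ra_1,Ra_2,Ra_3$ contains $\overline B_X(o,cR)$.

*Proof.* We use one fact of plane geometry.

> $(*)$ In a sector of angle $2\eta<\pi$, the chord joining the two boundary points at radius $r$ meets every ray of the sector at radius at least $r\cos\eta$.

Apply $(*)$ to the three arcs of $O$. It shows that $A$ meets every ray with direction in $O$ at radius at least $R\cos(5\pi/12)$.

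Now take an arc of $O$ of length $\pi$. Its sector is a half-plane, and $A$ meets both boundary rays. Hence $o\in A$. Since every ray lies in a sector, $tv\in A$ implies $t'v\in A$ for $0\le t'\le t$.

Say that $A$ *covers* a subgraph $G$ *to radius $r$* if $tv\in A$ for all $v\in G$ and $0\le t\le r$. We have shown that $A$ covers $O$ to radius $R\cos(5\pi/12)$.

Suppose that $A$ covers $G$ to radius $r$. By $(*)$, it covers any ear of length $2\eta<\pi$ with ends in $G$ to radius $r\cos\eta$. Apply this to the two families in Lemma 1 and then to the families in Lemma 2. We find that $A$ covers $G_n$ to radius
$$R\cos\frac{5\pi}{12}\cdot\cos^2\frac\ell2\cdot\prod_{j=32}^{n-1}\cos\eta_j\ \ge\ cR .$$
Every point of $\Gamma$ lies in some $G_n$, so the proposition follows. ∎

Since $\Gamma$ is unbounded, we can fix points $v_1,v_2,\ldots\in\Gamma$ with
$$d_\Gamma(v_i,v_j)\ge5\pi\qquad(i\ne j). \tag{1}$$
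By Proposition 4, $\operatorname{conv}\{Ra_1,Ra_2,Ra_3\}$ contains all the points $cRv_i$. Their pairwise distances equal $2cR$. The hull is therefore not totally bounded, and its closure is not compact.

For the CAT($-1$) example, take the hyperbolic cone over $\Gamma$. Its sectors are sectors of the hyperbolic plane. By the formula for hyperbolic right triangles, $(*)$ holds with $r\cos\eta$ replaced by the number $r'$ satisfying $\tanh r'=\tanh r\cos\eta$. The same proof shows that the hull contains the ball about $o$ of radius $r_*=\operatorname{artanh}(c\tanh R)>0$. The points $r_*v_i$ have pairwise distances $2r_*$. This proves Theorem A. ∎

**Remark.** The same argument applies to the locally compact cones $C(G_n)$, with the same constant $c$. Since $\operatorname{diam}G_n\to\infty$, three-point hulls of diameter at most $2$ admit no uniform bound on their covering numbers at scale $c/2$. This holds even among locally compact two-dimensional Hadamard spaces.

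## 5. Proof of Theorem B

We glue the segments in the directions $v_i$ to a dense family of segments in $Y$. The gluing map is not an isometry, so (F2) does not apply directly. However, the directions $v_i$ are so far apart that each individual quadrilateral lifts to a space to which (F2) does apply.

### 5.1. The space $Z$

Let $(y_i)_{i\ge1}$ be dense in $Y$. Put
$$S_i=\{tv_i:0\le t\le d_Y(y_0,y_i)\},\qquad S=\bigcup_iS_i\subset X.$$
Let $\varphi:S\to Y$ map each $S_i$ isometrically onto $[y_0,y_i]$, with $\varphi(o)=y_0$. If $s\in S_i$ and $s'\in S_j$ with $i\neq j$, then
$$d_Y(\varphi s,\varphi s')\le|s|+|s'|=d_X(s,s').$$
Thus $\varphi$ is 1-Lipschitz.

Let $\rho$ be the quotient pseudometric on $X\sqcup Y$ for the identifications $s\sim\varphi(s)$. It is the infimum of the lengths of finite chains made of steps in $X$, steps in $Y$, and jumps of length zero between $s$ and $\varphi(s)$.

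Since $\varphi$ is 1-Lipschitz, any part of a chain that leaves $Y$ and returns to it can be replaced by one step in $Y$ without increasing the length. Hence, for $x,x'\in X$ and $y,y'\in Y$,
$$
\begin{aligned}
\rho(y,y')&=d_Y(y,y'),\\
\rho(x,y)&=\inf_{s\in S}\big[d_X(x,s)+d_Y(\varphi s,y)\big],\\
\rho(x,x')&=\min\Big\{d_X(x,x'),\ \inf_{s,s'\in S}\big[d_X(x,s)+d_Y(\varphi s,\varphi s')+d_X(s',x')\big]\Big\}.
\end{aligned}\tag{2}
$$

Let $Z$ be the completion of the associated metric space, and let $\iota:X\to Z$ be the natural map. By (2), $Y$ embeds isometrically in $Z$. The set $\iota(X)$ contains every $y_i$, so it is dense in $Z$. In particular, $Z$ is separable.

Call the chains appearing in (2), other than the single step from $x$ to $x'$ in $X$, *$Y$-routes*. In such a route, $s$ is the *exit* of $x$, and $s'$ is the exit of $x'$.

Call two points of $X$ *adjacent* if neither is $o$ and their directions are at distance less than $\pi$. Nonadjacent points satisfy $d_X(x,x')=|x|+|x'|$. This has two consequences.

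**(a)** If $x,x'$ are nonadjacent, the $Y$-route with both exits equal to $o$ has length $d_X(x,x')$.

**(b)** In any $Y$-route, we may assume that the exit $s$ of an endpoint $x$ either equals $o$ or is adjacent to $x$. Otherwise, replace $s$ by $o$. This shortens the step in $X$ by $|s|$ and lengthens the step in $Y$ by at most $|s|$.

From now on, all $Y$-routes are normalized as in (b).

**Lemma 5.** The map $\iota$ is isometric on every sector.

*Proof.* Let $x,x'$ lie in a sector, and consider a $Y$-route between them with exits $s,s'$.

If neither exit is $o$, their directions are at distance less than $3\pi$. By (1), they lie in a common $S_i$. This is also true if one exit is $o$, since $o$ belongs to every $S_i$.

As $\varphi$ is isometric on $S_i$, the route has length
$$d_X(x,s)+d_X(s,s')+d_X(s',x')\ge d_X(x,x').$$
Now apply (2). ∎

### 5.2. The curvature bound

**Lemma 6.** The space $Z$ satisfies (Q).

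*Proof.* By continuity, it suffices to prove (Q) for $\rho$ and points $z_1,\dots,z_4\in X\sqcup Y$.

Consider the 4-cycle of indices. Call its side $(k,k+1)$ *direct* if $z_k,z_{k+1}$ are adjacent points of $X$ and
$$\rho(z_k,z_{k+1})=d_X(z_k,z_{k+1}).$$
If all four sides are direct, the claim follows from (Q) in $X$ and the inequality $\rho\le d_X$.

Otherwise, fix $\varepsilon>0$. By (2) and (a), each non-direct side has a $Y$-route of length at most $\rho(z_k,z_{k+1})+\varepsilon$. Choose one for each such side.

Delete the non-direct sides from the 4-cycle. Each remaining component is either a single index representing a point of $Y$, or a path with at most three sides whose indices represent points of $X$. Call a component of the second kind a *block*. A block may consist of a single index.

Each block $B$ has two exits, supplied by the chosen routes at its two ends. If neither exit is $o$, they are connected by at most five adjacencies: one at each end and at most three inside the block. Their directions are then at distance less than $5\pi$. By (1), both exits lie in a single segment $S_{i(B)}$. If one exit is $o$, the same conclusion is immediate.

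For each block $B$, take a separate copy $X_B$ of $X$. Glue it to $Y$ **only along $S_{i(B)}$**, using $\varphi$. Each of these at most four gluings is along an isometry of compact geodesic segments. By (F2), the resulting space $W$ is CAT(0).

Define $\tilde z_k\in W$ to be the copy of $z_k$ in $X_B$ if $k\in B$, and $z_k$ itself if $z_k\in Y$. Every direct side and every chosen route is present in $W$. Hence
$$d_W(\tilde z_k,\tilde z_{k+1})\le\rho(z_k,z_{k+1})+\varepsilon .$$
Conversely, every chain in $W$ projects to a chain of the same length in $X\sqcup Y$. Hence $\rho(z_k,z_l)\le d_W(\tilde z_k,\tilde z_l)$ for all $k,l$.

Applying (Q) in $W$ gives
$$\rho(z_1,z_3)^2+\rho(z_2,z_4)^2\le\sum_k\big(\rho(z_k,z_{k+1})+\varepsilon\big)^2 .$$
Let $\varepsilon\to0$. ∎

**Lemma 7.** The space $Z$ is a Hadamard space.

*Proof.* Since $X$ and $Y$ are geodesic, any chain can be subdivided at half its length. Thus $\rho$ has approximate midpoints, and so does the completion $Z$.

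Given $p,q\in Z$ at distance $D$, choose points $m_k$ within $D/2+1/k$ of both. Applying (Q) to $p,m_k,q,m_l$ gives
$$d(m_k,m_l)^2\le2(D/2+1/k)^2+2(D/2+1/l)^2-D^2 .$$
So $(m_k)$ is Cauchy, and its limit is a midpoint of $p$ and $q$. A complete metric space with midpoints is geodesic. Lemma 6 and (F3) now show that $Z$ is CAT(0). ∎

### 5.3. The hull

Fix $R>0$. Put $z_j=\iota(Ra_j)$ and $H=\overline{\operatorname{conv}}\{z_1,z_2,z_3\}$. Lemma 5 gives
$$d_Z(y_0,\iota x)=|x|\qquad(x\in X). \tag{3}$$
Since balls are convex, $H\subseteq\overline B_Z(y_0,R)$.

By Lemma 5, $\iota$ maps segments in sectors to geodesics of $Z$. Hence $\iota^{-1}(H)$ is sector-convex. By Proposition 4 and (3), $H$ contains $\iota(X)\cap\overline B_Z(y_0,cR)$.

Since $\iota(X)$ is dense and $H$ is closed, $H$ contains the open ball of radius $cR$ about $y_0$. It therefore contains the closure of that ball, which is $\overline B_Z(y_0,cR)$ because $Z$ is geodesic.

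If $Y$ is bounded, then $Y\subseteq H$ for large $R$. Conversely, the closed convex hull of a finite set in a Hadamard space is bounded, and its iterated midpoints form a countable dense subset. All its subspaces are therefore bounded and separable. This proves Theorem B. ∎

## 6. Equilibrium problems

An *equilibrium* of $f:H\times H\to\mathbb R$ is a point $x$ such that $f(x,y)\ge0$ for all $y\in H$.

### 6.1. What fails

On the convex hull of finitely many points of a Hilbert space, Ky Fan's inequality gives an equilibrium for every continuous $f$ that vanishes on the diagonal and is quasiconvex in its second argument. No monotonicity is needed. The corresponding statement in Hadamard spaces is false.

**Corollary C.**

1. The two-dimensional Hadamard space $X$ does not have the CHFP.
2. There is a Hadamard space $H$, equal to the closed convex hull of three points, that has a fixed-point-free $(1+\varepsilon)$-Lipschitz self-map for every $\varepsilon>0$.
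3. On this $H$ there is a Lipschitz bifunction without an equilibrium that vanishes on the diagonal and is strongly convex in its second argument.

In particular, pseudomonotonicity cannot be dropped from the existence theorem of [DP], even when the space is generated by three points.

*Proof.* (1) We use Klee's closed-ray argument. The graph $\Gamma$ is proper and unbounded, so it contains a geodesic ray $\gamma$. Let $K$ be the closed hull from Section 4 with $R=1$. It contains the points $c\gamma(t)$, and
$$d(c\gamma(t),c\gamma(t'))=2c\sin\big(\tfrac12\min\{|t-t'|,\pi\}\big).$$
So $t\mapsto c\gamma(t)$ is a homeomorphism from $[0,\infty)$ onto a closed subset of $K$. By Tietze's theorem, its inverse extends to a continuous map $\tau:K\to[0,\infty)$. The continuous self-map $x\mapsto c\gamma(\tau(x)+1)$ of $K$ has no fixed point.

(2) By Theorem B, some three-point hull $H$ contains an isometric copy of the closed unit ball $B$ of $\ell^2$. This copy is closed and convex. Let $P:H\to B$ be the nearest-point projection.

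For $0<\varepsilon\le1$, consider the Kakutani-type map
$$U(x_1,x_2,\dots)=\big(\varepsilon(1-\|x\|),x_1,x_2,\dots\big).$$
It maps $B$ into itself and is $\sqrt{1+\varepsilon^2}$-Lipschitz. A fixed point would have all coordinates equal and hence would be $0$, but $U(0)\ne0$. By (F4), $T=U\circ P$ has the required properties.

(3) Put $f(x,y)=d(Tx,y)^2-d(Tx,x)^2$. This function vanishes on the diagonal, and it is Lipschitz because $H$ is bounded. It is strongly convex in $y$ by the CAT(0) inequality. Finally, $f(x,Tx)<0$ for every $x$. ∎

### 6.2. What survives

Kimura and Kishi [KK] constructed resolvents of monotone bifunctions assuming the CHFP, which Corollary C shows to be a real restriction. Khatibzadeh and Mohebbi [KM] obtained resolvents under additional conditions such as cyclic monotonicity. They asked whether the hypotheses of the next theorem suffice.

**Theorem D.** Let $H$ be any Hadamard space and let $\theta\ge0$. Suppose that $f:H\times H\to\mathbb R$ satisfies, for all $x,y$:

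* $f(x,x)=0$ and $f(x,y)+f(y,x)\le\theta\, d(x,y)^2$;
* $f(x,\cdot)$ is convex and lower semicontinuous;
* $f(\cdot,y)$ is upper semicontinuous.

Then for every $\lambda>\theta$ and $p\in H$ there is exactly one $z\in H$ with
$$f(z,y)+\lambda\langle\overrightarrow{pz},\overrightarrow{zy}\rangle\ge0\qquad\text{for all }y\in H. \tag{$E_{\lambda,p}$}$$
The map $p\mapsto z$ is $\lambda/(\lambda-\theta)$-Lipschitz.

*Proof.* **Step 1: uniqueness and the Lipschitz bound.** Let $\mu>\theta$, and suppose that $z$ and $z'$ solve $(E_{\mu,p})$ and $(E_{\mu,p'})$ respectively. Test each inequality at the other solution and add. This gives
$$0\le(\theta-\mu)d(z,z')^2+\mu\langle\overrightarrow{pp'},\overrightarrow{zz'}\rangle .$$
By (CS),
$$d(z,z')\le\frac{\mu}{\mu-\theta}\,d(p,p'). \tag{4}$$

**Step 2: existence for the parameter $2\lambda$.** Put
$$g(x,y)=f(x,y)+\lambda\big(d(p,y)^2-d(p,x)^2\big),\qquad M(y)=\{z:g(y,z)\le0\}.$$
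Each $M(y)$ is closed and convex.

It is also bounded. Indeed, by lower semicontinuity, $f(y,\cdot)\ge f(y,p)-1$ on some ball $\overline B(p,\delta)$. Convexity then gives $f(y,z)\ge f(y,p)-1-d(p,z)/\delta$ for all $z$. Hence $g(y,z)\to\infty$ as $d(p,z)\to\infty$.

Given $y_1,\dots,y_m$ and probability weights $t=(t_i)$, let $b=b(t)$ be the barycenter, and put $V=\sum t_id(b,y_i)^2$. By (F5),
$$\sum t_i\,g(y_i,b)\le\theta V-\sum t_if(b,y_i)-\lambda V\le(\theta-\lambda)V\le0 .$$
So $b(t)\in M(y_i)$ for some $i$ with $t_i>0$. The classical KKM lemma, applied to the closed subsets $b^{-1}(M(y_i))$ of the simplex of weights, gives $\bigcap_iM(y_i)\ne\emptyset$. By (F4), there is a point $z\in\bigcap_{y\in H}M(y)$.

Fix $y\in H$. For $0<t<1$, let $w_t$ be the point of $[z,y]$ at distance $t\,d(z,y)$ from $z$. Strong convexity of $g(w_t,\cdot)$ gives
$$0=g(w_t,w_t)\le(1-t)g(w_t,z)+t\,g(w_t,y)-\lambda t(1-t)d(z,y)^2 .$$
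Since $g(w_t,z)\le0$, we obtain $g(w_t,y)\ge\lambda(1-t)d(z,y)^2$. Letting $t\to0$ and using upper semicontinuity yields $g(z,y)\ge\lambda d(z,y)^2$. This is exactly $(E_{2\lambda,p})$.

**Step 3: existence for the parameter $\lambda$.** By Steps 1 and 2, $(E_{2\lambda,q})$ has a unique solution $J(q)$ for every $q\in H$. Let $m(z)$ be the midpoint of $p$ and $z$. The map $m$ is $\frac12$-Lipschitz. By (4), $J\circ m$ has Lipschitz constant at most $\lambda/(2\lambda-\theta)<1$. Let $z$ be its fixed point, and put $w=m(z)$.

For every $y$, the CAT(0) inequality gives
$$
\begin{aligned}
2\langle\overrightarrow{wz},\overrightarrow{zy}\rangle&=d(w,y)^2-d(w,z)^2-d(z,y)^2\\
&\le\tfrac12\big(d(p,y)^2-d(p,z)^2-d(z,y)^2\big)=\langle\overrightarrow{pz},\overrightarrow{zy}\rangle .
\end{aligned}
$$
Since $z$ solves $(E_{2\lambda,w})$, it also solves $(E_{\lambda,p})$. ∎

The condition $\lambda>\theta$ is sharp. For $H=\mathbb R$, $\theta>0$ and $f(x,y)=-\theta x(y-x)$, the problem $(E_{\theta,p})$ has no solution when $p\ne0$.

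## References

* **[Ba1]** M. Bačák, *Convex Analysis and Optimization in Hadamard Spaces*, De Gruyter, 2014.
* **[Ba2]** M. Bačák, Old and new challenges in Hadamard spaces, *Japan. J. Math.* 18 (2023).
* **[BH]** M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
* **[BKS]** G. Basso, Y. Krifon and E. Soultanis, A non-compact convex hull in generalized non-positive curvature, *Math. Ann.* (2024).
* **[BN]** I. D. Berg and I. G. Nikolaev, Quasilinearization and curvature of Aleksandrov spaces, *Geom. Dedicata* 133 (2008).
* **[DP]** L. M. Després and N. Pischke, On strongly quasiconvex pseudomonotone equilibrium problems in Hadamard spaces, arXiv, June 2026.
* **[ES]** P. Erdős and H. Sachs, Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl, *Wiss. Z. Univ. Halle* 12 (1963).
* **[Gr]** M. Gromov, *Asymptotic Invariants of Infinite Groups*, LMS Lecture Note Series 182, 1993.
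* **[KK]** Y. Kimura and Y. Kishi, Equilibrium problems and their resolvents in Hadamard spaces, *J. Nonlinear Convex Anal.* 19 (2018).
* **[KM]** H. Khatibzadeh and V. Mohebbi, Monotone and pseudo-monotone equilibrium problems in Hadamard spaces, *J. Aust. Math. Soc.* 110 (2021).
* **[LP]** A. Lytchak and A. Petrunin, About every convex set in any generic Riemannian manifold, *J. Reine Angew. Math.* 782 (2022).
* **[Mo1]** N. Monod, Superrigidity for irreducible lattices and geometric splitting, *J. Amer. Math. Soc.* 19 (2006).
* **[Mo2]** N. Monod, Extreme points in non-positive curvature, *Studia Math.* 234 (2016).
* **[St]** K.-T. Sturm, Probability measures on metric spaces of nonpositive curvature, *Contemp. Math.* 338 (2003).
* **[SV]** S. Shabanian and S. M. Vaezpour, A minimax inequality and its applications to fixed point theorems in CAT(0) spaces, *Fixed Point Theory Appl.* (2011).
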